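\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle_Q}

\title[The functional renormalisation group in 4D]
{The Functional Renormalisation Group of the 4D Elastic Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

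\begin{document}

\begin{abstract}
We prove that Fisher's functional renormalisation group equation governs
a scalar elastic manifold in a Gaussian random potential in the critical
dimension four. We consider ground states at length scale
$\exp(8\pi^2t/\lambda)$, as the disorder variance $\lambda$ tends to zero.
For \emph{every} $t\ge0$, the renormalised disorder correlator converges to
the unique positive definite solution of the equation. The height at a site
is asymptotically Gaussian, with a variance determined by this solution.
Dimensional reduction gives the correct variance up to an explicit Larkin
time, at which a cusp forms, and it fails at all later times.
\end{abstract}

\maketitle

\subsection*{AI statement}
This paper was written by an AI system (Claude). It has not been refereed.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

An elastic manifold in a random medium is described by a height function
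$\phi:\Z^d\to\R$ with formal energy
\begin{equation}\label{eq:energy}
 \cE(\phi)=\frac12\sum_{x\sim y}(\phi_x-\phi_y)^2-\sum_xV_x(\phi_x).
\end{equation}
The first sum is over edges, and the $V_x$ are independent stationary
Gaussian processes. This is the standard model for pinned domain walls and
charge density waves. For $d=1$ it is a directed polymer. The manifold is
rough for $d<4$ and flat for $d>4$, so dimension four is critical.

To all orders of perturbation theory, the ground state has the same variance
as in Larkin's model \cite{Lar70}, where $V_x$ is replaced by its
linearisation. This prediction is called \emph{dimensional reduction}, and it
is wrong at large scales. In 1986, Fisher \cite{Fis86} explained the failure
by renormalising the whole covariance function $\Delta$ of the force $V_x'$.
In dimension four, with $t$ proportional to the logarithm of the length scale,
his \emph{functional renormalisation group} (FRG) equation reads
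\begin{equation}\label{eq:FRG}
 \partial_t\Delta(t,u)
 =-\tfrac12\,\partial_u^2\bigl[\Delta(t,0)-\Delta(t,u)\bigr]^2 .
\end{equation}
Smooth solutions develop a singularity at $u=0$ in finite time. Much of the
physics of pinned systems rests on continuing \eqref{eq:FRG} past this time,
although the smoothness on which the expansion is based is then lost; see the
review \cite{Wie22}.

Rigorous results in the critical dimension have been limited to bounds.
Dembin, Elboim, Hadas and Peled \cite{DEHP24} showed that, for short-range
disorder of fixed strength in a box of side $L$, heights lie between
$(\log\log L)^{1/5}$ and $\log L$. To our knowledge, \eqref{eq:FRG} has not
been derived rigorously from \eqref{eq:energy} in any regime.

Our main result is such a derivation, for weak disorder and for all $t$.
It rests on two ideas that have analogues in the construction of the Critical 2D
KPZ Process \cite{BCC26}. The first, suggested by that work, is to control negative moments of a
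partition function through the convexity of its logarithm in the Gaussian
disorder. The second is to factorise the system at two well separated scales,
and to estimate a local and a global error separately.

The new difficulty is that the ground state responds to the \emph{derivative}
of the renormalised potential. A component of that potential with tiny
amplitude and tiny wavelength would be invisible in the limit, but it would
add a viscosity term to \eqref{eq:FRG}. We exclude this by a maximum principle
and a stopping time argument across scales.

\subsection{Elastic manifolds and the renormalised correlator}

Let $R(u)=\int\cos(\kappa u)\hat R(\dd\kappa)$, where $\hat R$ is a finite
symmetric measure with $\int|\kappa|^{p}\hat R(\dd\kappa)<\infty$ for some
$p>2$. Both short-range and periodic disorder are allowed. Set
\[
 \varrho\coloneqq-R',\qquad \Delta_0\coloneqq-R'',\qquad
 a_0\coloneqq\Delta_0(0),
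\]
and assume $a_0>0$. Let $\Lambda=(\Z/L\Z)^4$, with $L$ a power of two. Let
$(V_x)_{x\in\Lambda}$ be independent centred Gaussian processes with
$\E[V_x(u)V_x(v)]=\lambda R(u-v)$. Their paths are $C^1$ and grow sublinearly.

We select a length scale by means of a mass. For $t\ge0$, put
\[
 m_t\coloneqq e^{-8\pi^2t/\lambda},\qquad
 A_t\coloneqq m_t^2-\nabla^2,\qquad g_t\coloneqq A_t^{-1},
\]
where $\nabla^2$ is the lattice Laplacian. For $h:\Lambda\to\R$, define
\begin{equation}\label{eq:G}
 G_t[h]\coloneqq\max_{\phi\in\R^\Lambda}
 \Bigl\{\sum_xV_x(\phi_x)-\tfrac12(\phi-h)\cdot A_t(\phi-h)\Bigr\},
\end{equation}
and let $\phi^t[h]$ be the maximiser. For constant $h=u$, this is the ground
state of \eqref{eq:energy} in a parabolic well centred at $u$. Following
\cite{LD06}, the \emph{renormalised correlator} is
\[
 B^\lambda(t,u)\coloneqq
 \frac{1}{2\lambda|\Lambda|}\,\E\bigl[(G_t[u]-G_t[0])^2\bigr].
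\]
Its second derivative in $u$ is the normalised covariance of the total force
that the well exerts on the manifold.

\subsection{Main result: the functional renormalisation group}

By a \emph{solution} of \eqref{eq:FRG} we mean a continuous function
$\Delta$, even and positive definite in $u$, which satisfies \eqref{eq:FRG} in
the sense of distributions, with $\Delta(0,\cdot)=\Delta_0$. For a solution,
we write
\[
 a(t)\coloneqq\Delta(t,0),\qquad y(t,u)\coloneqq a(t)-\Delta(t,u)\ge0,\qquad
 B(t,u)\coloneqq\int_0^u(u-v)\Delta(t,v)\,\dd v .
\]

\begin{theorem}[Functional renormalisation group]\label{thm:main}
Equation \eqref{eq:FRG} has a unique solution on $[0,\infty)\times\R$.
Fix $T>0$ and let $\lambda\downarrow0$, with any choice of
$L=L(\lambda)\ge1/m_T$. Then
\[
 B^\lambda\to B\quad\text{and}\quad\partial_uB^\lambda\to\partial_uB
 \qquad\text{locally uniformly on }[0,T]\times\R .
\]
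Moreover, for every $t\in[0,T]$, with convergence of all moments,
\begin{equation}\label{eq:CLT}
 \phi_0^t[0]\ \xrightarrow{\ d\ }\
 \mathcal N\Bigl(0,\int_0^ta(s)\,\dd s\Bigr).
\end{equation}
\end{theorem}

\subsection{First properties: the Larkin transition and the cusp}

Dimensional reduction predicts the variance $a_0t$ in \eqref{eq:CLT}. Define
the \emph{Larkin time} by $t_{\rm L}\coloneqq1/(3z_0)$, where
$z_0\coloneqq\int\kappa^4\hat R(\dd\kappa)\in(0,\infty]$.

\begin{theorem}[Larkin transition]\label{thm:Larkin}
The solution of \eqref{eq:FRG} has the following properties.
\begin{enumerate}
\item The function $a$ is nonincreasing, and its decrease is carried by a
linear cusp: for $s<t$,
\[
 a(s)-a(t)=\lim_{u\to0}\int_s^t
 \Bigl(\frac{\Delta(r,0)-\Delta(r,u)}{u}\Bigr)^2\dd r .
\]
\item We have $a(t)=a_0$ if and only if $t\le t_{\rm L}$. Hence the variance
in \eqref{eq:CLT} equals $a_0t$ for $t\le t_{\rm L}$, and it is strictly
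smaller for $t>t_{\rm L}$.
\item For all $t$, this variance is at most $\sqrt{2R(0)\,t}$.
\end{enumerate}
\end{theorem}

\begin{remark}[An explicit example]
Let $\Delta_0$ be $1$-periodic and equal to $\frac1{36}-\frac16u(1-u)$ on
$[0,1]$. This is the periodic fixed point of \cite{GL95}. Then
$\Delta(t,u)=\Delta_0(u)/(1+t)$, and the variance in \eqref{eq:CLT} is
$\frac1{36}\log(1+t)$.
\end{remark}

\begin{remark}[Fixed disorder strength]
For fixed $\lambda$ and short-range disorder, a self-similar solution of
\eqref{eq:FRG} predicts heights of order $(\log L)^{0.2083\ldots}$; see
\cite{DEHP24}. We do not prove this, since $t$ stays bounded in
Theorem~\ref{thm:main}. Proposition~\ref{prop:convex} below does hold for every
$\lambda$, also with Dirichlet boundary conditions. For our class of disorder
it gives the upper bound $O(\sqrt{\log L})$ at each site.
\end{remark}

\subsection{Relation to earlier work}

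The model of \cite{DEHP24} was studied with fractional Brownian disorder in
\cite{DEP25}. Ben Arous and Kivimae \cite{BK24} solved the limit in which
$\phi$ has infinitely many components. The interpretation of the cusp through
jumps of the ground state is due to Balents, Bouchaud and M\'ezard
\cite{BBM96}. Our scaling is the elliptic counterpart of the intermediate
disorder scaling of \cite{CSZ17}. A close relative of Theorem~\ref{thm:main}
is the result of Dunlap and Gu \cite{DG22} on the nonlinear 2D stochastic heat
equation. There too a whole function is renormalised, but only below a
critical coupling.

In \cite{BCC26}, which builds on Liu and Xie \cite{LX26}, Gaussian convexity
is used in the order of the moment, through a theorem of Chen \cite{Che26}.
A convexity defect then bounds covariances. Here we fix the order at $-1$ and
vary the force and the elastic kernel instead, through Pr\'ekopa's theorem
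\cite{Pre73}. The resulting defect bounds a Wasserstein distance, by the
argument of Maurey \cite{Mau91} and Bobkov and Ledoux \cite{BL00}. Our
factorisation plays the role of the two-time factorisation of \cite{BCC26},
which builds on Gu and Tsai \cite{GT26}. Its proof is different, because ground
states do not solve a linear equation.

Shift invariance (the statistical tilt symmetry, see \cite{DEHP24}) and the
ordering of ground states (compare \cite{Mid92}) are classical. We also use
standard tools from the theory of viscosity solutions: doubling of variables
\cite{CIL92}, convergence of monotone schemes \cite{BS91}, and Ishii's passage
to distributional solutions \cite{Ish95}.

\subsubsection*{Notational conventions}
Constants $c,C$ may depend on $R$ and $T$, and $\lambda$ is always small.
Error terms are uniform in $L$ and in the parameters of the statement at hand.
We write $\av{f}$ for the average of $f$ over a cube $Q$, and $\|f\|$ for its
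$\ell^2(\Lambda)$ norm. A random variable $X$ is
\emph{$\sigma^2$-subgaussian} if $\E e^{\theta X}\le e^{\theta^2\sigma^2/2}$
for all $\theta\in\R$. It is \emph{negligible} if $\|X\|_{L^p}=O(\lambda^n)$
for all $p,n<\infty$. It suffices to check this for $p=1$ when every moment of
$X$ is polynomially bounded in $1/\lambda$. A maximum of polynomially many
uniformly negligible variables is negligible. An event is negligible if its
indicator is.

\section{Strategy of the proof and organisation of the paper}

\subsection{Notation}

Set $\psi^t[h]\coloneqq\phi^t[h]-h$ and $F^t[h]\coloneqq A_t\psi^t[h]$. The
first order condition in \eqref{eq:G} gives $F_x^t[h]=V_x'(\phi^t_x[h])$. We
omit $t$ when it is fixed.

\begin{lemma}\label{lem:basic}
Let $h,h',h_0$ be deterministic.
\begin{enumerate}
\item[(a)] The maximiser $\phi[h]$ is a.s.\ unique, $\psi[h]$ has a symmetric
law, and $F[h]$ is the gradient of $G$ at $h$. The finite-dimensional laws of
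$(G[h+h_0],\psi[h+h_0])_h$ do not depend on $h_0$.
\item[(b)] If $Ah\le Ah'$, then $\phi[h]\le\phi[h']$ a.s. In general,
$\E|\phi_x[h]-\phi_x[h']|\le(g|A(h-h')|)_x$.
\item[(c)] We have
\begin{equation}\label{eq:identity}
 \frac{\partial}{\partial h_x}\E\bigl[G[h]\,G[0]\bigr]
 =-\lambda\,\E\,\varrho\bigl(\phi_x[h]-\phi_x[0]\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The law of $V$ is invariant under $V_x\mapsto V_x(h_{0,x}+\cdot)$ and under
$V_x\mapsto V_x(-\cdot)$. The function $G[h]+\frac12h\cdot Ah$ is convex in
$h$, and $A\phi$ is a subgradient for every maximiser $\phi$. So the maximiser
is unique for almost every $h$. By the first invariance, it is then a.s.\
unique for each $h$. The other claims follow.

(b) The field $\phi[h]$ minimises
$\cE(\phi)+\frac12m^2\|\phi\|^2-f\cdot\phi$, with force $f=Ah$, and
\begin{equation}\label{eq:submod}
 \cE(\phi\wedge\phi')+\cE(\phi\vee\phi')\le\cE(\phi)+\cE(\phi').
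\end{equation}
If $f\le f'$, replacing the minimisers $(\phi,\phi')$ by
$(\phi\wedge\phi',\phi\vee\phi')$ does not increase the total cost. Uniqueness
gives $\phi\le\phi'$. In general, both minimisers lie between those with forces
$f\wedge f'$ and $f\vee f'$, whose means differ by $g|f-f'|$.

(c) We use Price's formula \cite{Pri58}. If a centred Gaussian vector $W$ has
a covariance $\Sigma$ depending in a $C^1$ way on a parameter, and $\Psi$ is
smooth with polynomially bounded derivatives, then the derivative of
$\E\Psi(W)$ is $\frac12\sum_{i,j}\Sigma_{ij}'\E\,\partial_{ij}\Psi(W)$.
Replace $G[h]$ by
\[
 \beta^{-1}\log\sum_{\psi\in S}
 \exp\beta\Bigl\{\sum_zV_z(h_z+\psi_z)-\tfrac12\psi\cdot A\psi\Bigr\},
\]
with $S\subset\R^\Lambda$ finite, and likewise for $G[0]$. Only the covariances
between the two Gaussian families depend on $h$. They equal
$\lambda\sum_zR(h_z+\psi_z-\psi_z')$. So the derivative in $h_x$ is
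$\lambda\E R'(h_x+\psi_x-\psi_x')$, where $\psi,\psi'$ are sampled from the two
Gibbs measures. Integrate in $h_x$, and let $S$ increase to a dense set with
$\beta^{-1}\log|S|\to0$. The Gibbs measures concentrate on the unique
maximisers, and we obtain \eqref{eq:identity} in integrated form. Its right
side is continuous by (b).
\end{proof}

By \eqref{eq:identity},
\begin{equation}\label{eq:rho}
 \rho_t(u)\coloneqq\partial_uB^\lambda(t,u)
 =\E\,\varrho\bigl(\phi^t_0[u]-\phi^t_0[0]\bigr)
 =\int\frac{\sin\kappa u}{\kappa}\,\mu_t(\dd\kappa).
\end{equation}
The middle expression is bounded, and it is $a_0$-Lipschitz by
Lemma~\ref{lem:basic}(b). The last one comes from Bochner's theorem for the
stationary process $u\mapsto G_t[u]$. The measure $\mu_t$ is symmetric, with
mass at most $a_0$.

We fix the parameters
\[
 \tau\coloneqq\lambda^{1/3},\qquad M\coloneqq e^{(\log\lambda)^2},\qquad
 \omega\coloneqq\sqrt{\lambda\log M}=\lambda^{1/2}|\log\lambda|,\qquad
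 \T\coloneqq\tau\Z\cap[0,T].
\]
Thus $\omega=o(\tau)$, and $1/M$ is negligible. Let $\ell_s$ be the power of
two in $[M/m_s,2M/m_s)$. A \emph{cube of level $s$} is a dyadic cube of side
$\ell_s$. Note that $\ell_sm_{s+\tau}$ is negligible. We call $h$ \emph{flat at
level $s$} if it is the sum of a constant and a function $h^\circ$ with
\[
 |h^\circ|\le1,\qquad|\nabla h^\circ|\le\lambda/\ell_s,\qquad
 |\nabla^2h^\circ|\le\ell_s^{-2}.
\]

\subsection{Strategy of the proof of Theorem~\ref{thm:main}}

The first step is a factorisation. On a cube of level $s$, the ground state
$\phi^t$ looks like the ground state with mass $m_s$, in a well centred at
$\av{\phi^t}$.

\begin{proposition}[Local approximation]\label{prop:local}
Let $f:\R^2\to\mathbb C$ be bounded and Lipschitz, and set
$f_s(u,u')\coloneqq\E f(\phi_0^s[u],\phi_0^s[u'])$. Let $0\le s\le t-\tau$ and
$t\le T$. If $Q$ is a cube of level $s$ and $h,h'$ are flat at level $s$, then
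\[
 \Bigl\|\av{f(\phi^t[h],\phi^t[h'])}
 -f_s\bigl(\av{\phi^t[h]},\av{\phi^t[h']}\bigr)\Bigr\|_{L^2}\le C_f\,\omega .
\]
\end{proposition}

Taking $f(u,u')=\varrho(u-u')$ and expectations, we get
\begin{equation}\label{eq:recursion}
 \rho_t(u)=\E\,\rho_s(u+\xi_u)+O(\omega),\qquad
 \xi_u\coloneqq\av{\psi^t[u]-\psi^t[0]} .
\end{equation}
By Corollary~\ref{cor:subg} below, $\xi_u$ is $C(t-s)$-subgaussian and
$\psi_0^t$ is $C(t+\lambda)$-subgaussian. Hence, for all $s,t\in[0,T]$,
\begin{equation}\label{eq:equi}
 \|\rho_t-\varrho\|_\infty\le C\sqrt{t+\lambda},\qquad
 \|\rho_t-\rho_s\|_\infty\le C\sqrt{|t-s|+\tau}.
\end{equation}
(If $s<t<s+\tau$, compare both functions with $\rho_{s-\tau}$, or with
$\varrho$ when $s<\tau$.) So every sequence $\lambda\downarrow0$ has a
subsequence along which $\rho_t(u)$ converges locally uniformly, to a bounded
continuous function $\rho^*(t,u)$ with $\rho^*(0,\cdot)=\varrho$.

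The second step identifies the variance of $\xi_u$. With $Q$ of level $t-\tau$,
set
\[
 \Gamma_t(u)\coloneqq\tau^{-1}\Cov\bigl(\av{\psi^t[u]},\av{\psi^t[0]}\bigr),
 \qquad\text{so that}\qquad\E\,\xi_u^2=2\tau\bigl(\Gamma_t(0)-\Gamma_t(u)\bigr).
\]

\begin{proposition}[Global approximation]\label{prop:global}
Along such a subsequence, $\Delta\coloneqq\partial_u\rho^*$ exists, is jointly
continuous, and is even and positive definite in $u$. If $t_\lambda\in\T$,
$t_\lambda\ge2\tau$ and $(t_\lambda,u_\lambda)\to(t,u)$, then
$\Gamma_{t_\lambda}(u_\lambda)\to\Delta(t,u)$.
\end{proposition}

\begin{proposition}[Uniqueness]\label{prop:unique}
Equation \eqref{eq:FRG} has at most one solution on $[0,T]\times\R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a subsequence as above, and define $a,y$ from $\Delta=\partial_u\rho^*$.

\emph{Step 1: viscosity form.} Let $\chi$ be smooth with compact support, and
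let $\rho^*-\chi$ have a strict local maximum at $(t,u)$, with $0<t<T$. Choose
points $(t_\lambda,u_\lambda)\to(t,u)$ that maximise $\rho-\chi$ over the part
of $\T\times\R$ in a fixed neighbourhood. Then \eqref{eq:recursion} gives
\[
 \chi(t_\lambda,u_\lambda)
 \le\E\,\chi(t_\lambda-\tau,u_\lambda+\xi_{u_\lambda})+O(\omega).
\]
Expand, divide by $\tau$, and use Proposition~\ref{prop:global}. This yields
$\partial_t\chi\le y\,\partial_u^2\chi$ at $(t,u)$.

\emph{Step 2: distributional form.} Consider the sup-convolution
\[
 \tilde\rho(t,u)\coloneqq\max_{s,v}
 \Bigl\{\rho^*(s,v)-\frac{(u-v)^2}{2\eps}-\frac{(t-s)^2}{2\eps'}\Bigr\}
\]
on a compact subset of $(0,T)\times\R$. It is semiconvex, so it is twice
differentiable a.e., with $\partial_u^2\tilde\rho\ge-1/\eps$. At such a point,
its second order jet is a superjet of $\rho^*$ at the maximiser $(s,v)$
\cite[Appendix]{CIL92}. By Step 1,
\[
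 \partial_u\tilde\rho=\Delta(s,v),\qquad
 \partial_t\tilde\rho\le(a(s)-\partial_u\tilde\rho)\,\partial_u^2\tilde\rho .
\]
We have $|v-u|\le C\sqrt\eps$ and $|s-t|\le C\sqrt{\eps'}$. So
$|a(s)-a(t)|\le\theta$, where $\theta\to0$ as $\eps'\to0$. With
$\tilde y\coloneqq a(t)+\theta-\partial_u\tilde\rho\ge0$, we get
\[
 \partial_t\tilde\rho\le\tilde y\,\partial_u^2\tilde\rho+2\theta/\eps
 =\partial_u(-\tfrac12\tilde y^2)+2\theta/\eps\qquad\text{a.e.}
\]
The function $-\frac12\tilde y^2+Cu/\eps$ is nondecreasing in $u$, so its
distributional derivative dominates its pointwise derivative. The last
inequality therefore holds in distributions. Letting $\eps'\to0$ and then
$\eps\to0$ gives $\partial_t\rho^*\le-\frac12\partial_u(y^2)$. Both sides are
odd in $u$, so they are equal. Differentiating in $u$ gives \eqref{eq:FRG}.

By Proposition~\ref{prop:unique}, the limit does not depend on the
subsequence. This proves the convergence of $\partial_uB^\lambda$ and of
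$B^\lambda$. Since $T$ is arbitrary, it also proves global existence.

\emph{Step 3: the height.} Let
$\varphi_t\coloneqq\E e^{i\theta\psi_0^t[0]}$. Proposition~\ref{prop:local},
with $f(u,u')=e^{i\theta u}$, gives
$\varphi_t=\varphi_s\,\E e^{i\theta\av{\psi^t[0]}}+O(\omega)$. By
Proposition~\ref{prop:global}, uniformly over $t\in\T$ with $t\ge2\tau$,
\[
 \varphi_t=\varphi_{t-\tau}\bigl(1-\tfrac12\theta^2a(t)\tau\bigr)+o(\tau).
\]
Also $\varphi_\tau\to1$, and a last step of length in $[\tau,2\tau)$ changes
$\varphi$ by $o(1)$. This proves \eqref{eq:CLT}. Moments converge by the
subgaussian bound.
\end{proof}

\subsection{Organisation of the rest of the article}

Section~\ref{sec:convex} contains the convexity estimates.
Sections~\ref{sec:local} and~\ref{sec:global} prove the local and global
approximations. Section~\ref{sec:pde} is deterministic, and proves
Proposition~\ref{prop:unique} and Theorem~\ref{thm:Larkin}.

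\section{Gaussian convexity estimates}\label{sec:convex}

\subsection{Negative moments and the law of the force}

For any positive definite matrix $A$, let $F^A=(V_x'(\phi_x))_x$, where $\phi$
maximises $\sum_xV_x(\phi_x)-\frac12\phi\cdot A\phi$. The maximiser is a.s.\
unique, by the proof of Lemma~\ref{lem:basic}(a).

\begin{proposition}[Domination and stability]\label{prop:convex}
For every $\lambda>0$ and $h\in\R^\Lambda$, the variable $h\cdot F^A$ is
$\lambda a_0\|h\|^2$-subgaussian. Moreover, the laws of $F^{A}$ and $F^{A'}$
have a coupling with
\begin{equation}\label{eq:W2}
 \E\|F^{A}-F^{A'}\|^2\le4\lambda a_0\,\mathsf D,\qquad
 \mathsf D\coloneqq\log\frac{\det(\frac12(A+A'))^2}{\det A\,\det A'} .
\end{equation}
\end{proposition}

We use two results from \cite{Pre73}. Marginals of log-concave functions are
log-concave. If nonnegative measurable functions satisfy
$p(\frac{x+x'}2)^2\ge q(x)q'(x')$ for all $x,x'$, then
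$(\int p)^2\ge\int q\int q'$ (the Pr\'ekopa--Leindler inequality).

\begin{proof}
Fix $\beta>0$. Given $V$, sample $\phi$ with density proportional to
$\exp\beta\{\sum_xV_x(\phi_x)-\frac12\phi\cdot A\phi\}$. Let $P_A$ be the law
of $(V_x'(\phi_x))_x$, averaged over $V$. It is symmetric. Introduce the
partition function
\[
 Z(V,f,A)\coloneqq\int_{\R^\Lambda}\exp\beta\Bigl\{
 \sum_x\bigl(V_x(\eta_x)-V_x(0)\bigr)-f\cdot\eta-\tfrac12\eta\cdot A\eta
 \Bigr\}\dd\eta .
\]
The Gibbs density at $\phi$ equals $1/Z(V(\phi+\cdot),A\phi,A)$. By
stationarity and the substitution $f=A\phi$, for bounded $\varphi$,
\[
 \int\varphi\,\dd P_A
 =\frac1{\det A}\int_{\R^\Lambda}
 \E\Bigl[\frac{\varphi(V'(0))}{Z(V,f,A)}\Bigr]\dd f .
\]
Write $V_x=V_x'(0)\varrho/a_0+V_x^\perp$, where $V^\perp$ is independent of
$V'(0)$. Let $\gamma$ be the density of $V'(0)$, which is Gaussian with
covariance $\sigma^2I$, where $\sigma^2=\lambda a_0$. Then $P_A$ has density
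$\gamma(F)\Pi(F,A)/\det A$, with
\[
 \Pi(F,A)\coloneqq\int_{\R^\Lambda}
 \E\bigl[Z(F\varrho/a_0+V^\perp,f,A)^{-1}\bigr]\dd f .
\]
By H\"older's inequality, $\log Z$ is jointly convex in $(V,f,A)$. As $V^\perp$
is Gaussian, $\Pi$ is jointly log-concave. (To reduce to finite dimension,
truncate a Gaussian series for $V^\perp$, convergent in the norm
$\|V\|_*=\sup_{x,u}|V_x(u)|/(1+|u|)$. One may pass to the limit because
$Z^{-1}\le C'e^{C'\|V\|_*-|f|/C'}$, with $C'$ depending on $\beta,A,\Lambda$.)

Suppose that $\varphi(F)+\varphi'(F')\le\|F-F'\|^2/(4\sigma^2)$ for all $F,F'$.
We have
$\gamma(\frac{F+F'}2)^2=\gamma(F)\gamma(F')e^{\|F-F'\|^2/(4\sigma^2)}$. So the
Pr\'ekopa--Leindler inequality applies to
\[
 p=\gamma\,\Pi(\cdot,\tfrac12(A+A')),\qquad
 q=e^\varphi\gamma\,\Pi(\cdot,A),\qquad
 q'=e^{\varphi'}\gamma\,\Pi(\cdot,A'),
\]
and gives
\begin{equation}\label{eq:tau}
 \int e^{\varphi}\dd P_A\int e^{\varphi'}\dd P_{A'}\le e^{\mathsf D}.
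\end{equation}
Take $A=A'$, $\varphi(F)=h\cdot F$ and $\varphi'(F)=-h\cdot F-\sigma^2\|h\|^2$.
By symmetry of $P_A$, we get
$\int e^{h\cdot F}\dd P_A\le e^{\sigma^2\|h\|^2/2}$. For general $A,A'$,
Jensen's inequality turns \eqref{eq:tau} into
$\int\varphi\,\dd P_A+\int\varphi'\dd P_{A'}\le\mathsf D$. By Kantorovich
duality, this is \eqref{eq:W2} for $P_A$ and $P_{A'}$. As $\beta\to\infty$,
$P_A$ converges weakly to the law of $F^A$, and both bounds are preserved.
\end{proof}

\subsection{Consequences for the elastic manifold}

We write $\int_k$ for the average over the momenta $k\in(-\pi,\pi]^4$ of the
torus, and $\epsilon(k)\asymp|k|^2$ for the symbol of $-\nabla^2$. For
$p\ge1/L$, the fraction of momenta with $|k|\le p$ is at most $Cp^4$. If $Q$
has side $\ell$, the Fourier transform $\hat q$ of the uniform distribution on
$Q$ satisfies
\begin{equation}\label{eq:qhat}
 0\le1-|\hat q(k)|^2\le\min(1,C\ell^2|k|^2),\qquad\int_k|\hat q|^2=\ell^{-4}.
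\end{equation}
By Proposition~\ref{prop:convex}, the stationary field $F^t[0]$ has spectral
density at most $\lambda a_0$.

\begin{corollary}\label{cor:subg}
For every $h$, the variable $\psi_x^t[h]$ is $C(t+\lambda)$-subgaussian. If $Q$
has level $s\le t-\tau$, then $\av{\psi^t[h]}$ is $C(t-s)$-subgaussian. If
$Q'\subset Q$ are cubes with sides $\ell'\le\ell$, then
$\langle\psi^t[h]\rangle_{Q'}-\av{\psi^t[h]}$ is
$C\lambda(1+\log(\ell/\ell'))$-subgaussian.
\end{corollary}

\begin{proof}
The variable $f\cdot\psi^t=g_tf\cdot F^t$ is
$\lambda a_0\|g_tf\|^2$-subgaussian. In each case, every dyadic shell of
momenta contributes at most $C$ to $\|g_tf\|^2$. The momenta $|k|\le m_t$
contribute $O(1)$ in total. By \eqref{eq:qhat}, so do the momenta above the
inverse side of the smallest cube involved. In the last case, the momenta
$|k|\le1/\ell$ also contribute $O(1)$, because $|\hat f(k)|\le C\ell|k|$.
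\end{proof}

The next bound says that lowering the mass does not increase the fluctuations
at small scales. Let $v_s\coloneqq\E[\psi_0^s[0]^2]$, so that $v_s\le C$.

\begin{corollary}\label{cor:var}
If $Q$ has level $s\le t-\tau$ and $\psi=\psi^t[0]$, then
$\E\av{(\psi-\av\psi)^2}\le v_s+C\omega^2$.
\end{corollary}

\begin{proof}
Put $m=m_s$. In Fourier variables, the left side is the integral of the
spectral density of $\psi$ against $1-|\hat q|^2$. By \eqref{eq:qhat}, the
momenta $|k|\le Mm$ contribute at most $C\lambda\log(Mm\ell_s)\le C\omega^2$.
The others contribute at most $|\Lambda|^{-1}\E\|Pg_tF^t\|^2$, where $P$
projects onto $|k|>Mm$.

Apply \eqref{eq:W2} to $A_s$ and $A_t$. A momentum $|k|>m$ contributes at most
$Cm^4/|k|^4$ to $\mathsf D$. Any other contributes at most
$\log(m^2/m_t^2)\le C/\lambda$. Hence $\mathsf D\le C|\Lambda|m^4/\lambda$, and
there is a coupling with $\E\|F^t-F^s\|^2\le C|\Lambda|m^4$. On the range of
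$P$, we have $g_t\le C(Mm)^{-2}$ and $g_t\le(1+CM^{-2})g_s$. Therefore
\[
 \bigl(|\Lambda|^{-1}\E\|Pg_tF^t\|^2\bigr)^{1/2}
 \le(1+CM^{-2})\sqrt{v_s}+CM^{-2}.\qedhere
\]
\end{proof}

\section{Local approximation: proof of Proposition~\ref{prop:local}}
\label{sec:local}

Throughout this section, $m=m_s$ and $Q$ is a cube of level $s$. For a cube
$U$, set
\[
 d_U(x)\coloneqq m\dist_\infty(x,U),\qquad e_U\coloneqq m^2g_sd_U .
\]
Then $\phi^s[u\pm e_U]$ minimises
$\cE(\phi)+\frac12m^2\|\phi-(u\pm d_U)\|^2$. The kernel $m^2g_s$ is the law of
a random walk stopped at an exponential time of mean $m^{-2}$. It has
exponential tails at scale $1/m$, so
\begin{equation}\label{eq:eU}
 |e_U-d_U|\le C,\qquad
 0\le e_U(x)\le Ce^{-cm\dist_\infty(x,U^c)}\quad(x\in U).
\end{equation}

\subsection{A law of large numbers}

\begin{lemma}\label{lem:LLN}
Let $f:\R^2\to\mathbb C$ satisfy $|f(p)-f(q)|\le C(1+|p|+|q|)|p-q|$. Then
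$\av{f(\psi^s[u],\psi^s[u'])}$ differs from its mean by a negligible amount,
uniformly in $u,u'\in\R$.
\end{lemma}

\begin{proof}
Let $U$ and $U'$ be the cubes centred at $x$ with radii $\sqrt M/m$ and
$2\sqrt M/m$. Put $\phi^\pm=\phi^s[u\pm e_U]$. Then
$\phi^-\le\phi^s[u]\le\phi^+$, and $\E[\phi_x^+-\phi_x^-]=2e_U(x)$ is
negligible.

The outer boundary of $U'$ has at most $e^{C/\lambda}$ sites, and
$e_U\ge\sqrt M-C$ there. By Corollary~\ref{cor:subg}, outside an event of
probability $e^{C/\lambda-cM}$, we have $\phi^-\le u\le\phi^+$ on this
boundary. Let $\phi^D$ be the largest minimiser of
$\cE+\frac12m^2\|\cdot-u\|^2$ in $U'$, with boundary value $u$. The exchange
argument of Lemma~\ref{lem:basic}(b), applied inside $U'$, then gives
$\phi^-\le\phi^D\le\phi^+$.

It follows that $\psi_x^s[u]$ differs by a negligible amount from
$\phi_x^D-u$, truncated to $[-1/\lambda,1/\lambda]$. This variable depends only
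on the disorder in $U'$. After this replacement, the average over $Q$ has
variance at most $C\lambda^{-4}|U'|/|Q|\le C\lambda^{-4}M^{-2}$.
\end{proof}

\subsection{Comparing ground states with different masses}

Let $\mathbb G\coloneqq\lambda\Z\cap[-1/\lambda,1/\lambda]$.

\begin{lemma}\label{lem:compare}
Let $h=h^\circ$ be flat at level $s$, and put $\phi=\phi^t[h]$. Let $\bar u$ be
the point of $\mathbb G$ nearest to $\av\phi$. Then
$\E\bigl[\av{|\phi-\phi^s[\bar u]|}^2\bigr]\le C\omega^2$.
\end{lemma}

\begin{proof}
Write $X\preceq Y$ if $(X-Y)_+$ is negligible. Fix $u,\delta\in\mathbb G$ with
$\delta\ge0$.

\emph{Step 1: sorting three ground states.} Put
\[
 w=u+d_Q,\qquad\eta=\phi^s[u+e_Q],\qquad\eta'=\phi^s[u+\delta+e_Q]\ge\eta .
\]
Use $\phi\wedge\eta$, $(\phi\vee\eta)\wedge\eta'$ and $\phi\vee\eta'$ as
competitors for $\phi$, $\eta$ and $\eta'$, respectively. By two applications
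of \eqref{eq:submod}, the sum of the three values of $\cE$ does not increase.
So the sum of the remaining terms cannot decrease.

For $\eta$ and $\eta'$ together, these terms change by
\[
 \frac{m^2}2\sum_x\bigl[(\phi\vee\eta-w)^2-(\eta-w)^2
 -2\delta(\phi-\eta')_+\bigr].
\]
For $\phi$, the remaining terms are $\frac12m_t^2\|\phi\|^2-A_th\cdot\phi$, and
$m_t^2+|A_th|\le Cm^2M^{-2}$. Hence
\begin{equation}\label{eq:sort}
\begin{split}
 2\delta\sum_x(\phi-\eta')_+
 &\le\sum_x\bigl[(\phi\vee\eta-w)^2-(\eta-w)^2\bigr]\\
 &\quad+CM^{-2}\sum_x(\phi-\eta)_+(1+|\phi|+|\eta|).
\end{split}
\end{equation}

\emph{Step 2: localisation.} By Corollary~\ref{cor:subg} and \eqref{eq:eU},
the $L^p$ norms of $(\phi_x-\eta_x)_+$ and $(\phi_x-w_x)_+$ are at most
$C_p\lambda^{-1}\exp\{-(d_Q(x)-2/\lambda)_+\}$. For $n\ge1$, at most
$Cn^4|Q|/M$ sites have $0<d_Q\le n$. So the last term of \eqref{eq:sort} is
negligible after division by $|Q|$. The square bracket is at most
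$(\phi-w)_+^2$, and the sum of this bound over $x\notin Q$ is also negligible
after division by $|Q|$.

Inside $Q$ we have $w=u$ and $\eta\ge\phi^s[u]$, with
$\E\av{\eta-\phi^s[u]}=\av{e_Q}\le C/M$. The same holds for $\eta'$ and
$\phi^s[u+\delta]$. We obtain
\[
 2\delta\av{(\phi-\phi^s[u+\delta])_+}
 \preceq\av{(\phi\vee\phi^s[u]-u)^2-\psi^s[u]^2}.
\]
By symmetry,
\[
 2\delta\av{(\phi^s[u-\delta]-\phi)_+}
 \preceq\av{(\phi\wedge\phi^s[u]-u)^2-\psi^s[u]^2}.
\]
The two right sides add up to $\av{(\phi-u)^2-\psi^s[u]^2}$.

\emph{Step 3: optimisation.} Let $X(u)\coloneqq\av{|\phi-\phi^s[u]|}$.
Pointwise,
\[
 |\phi-\phi^s[u]|\le(\phi-\phi^s[u+\delta])_++(\phi^s[u-\delta]-\phi)_+
 +\phi^s[u+\delta]-\phi^s[u-\delta].
\]
By Lemma~\ref{lem:LLN}, up to negligible errors,
$\av{\phi^s[u+\delta]-\phi^s[u-\delta]}=2\delta$ and $\av{\psi^s[u]^2}=v_s$.
Therefore
\[
 2\delta\bigl(X(u)-2\delta\bigr)\preceq\av{(\phi-u)^2}-v_s .
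\]
The grid has polynomial size, so this holds for all $u,\delta$ simultaneously.
Take $u=\bar u$, and take for $\delta$ the grid point nearest to $X(\bar u)/4$.
Outside a negligible event, both rounding errors are at most $\lambda$. Thus
\[
 \tfrac14X(\bar u)^2\preceq\av{(\phi-\av\phi)^2}-v_s+C\lambda^2 .
\]
Now $\phi=h+\psi^t[h]$, where $h$ oscillates by $O(\lambda)$ on $Q$ and
$\psi^t[h]$ has the law of $\psi^t[0]$. Take expectations and apply
Corollary~\ref{cor:var}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By shift invariance, Lemma~\ref{lem:compare} applies to $h$ and $h'$, with the
grid translated by their constant parts. Let $\bar u,\bar u'$ be the resulting
grid points. Up to $O(\omega)$ in $L^2$, we may replace
$\av{f(\phi^t[h],\phi^t[h'])}$ by $\av{f(\phi^s[\bar u],\phi^s[\bar u'])}$.
Lemma~\ref{lem:LLN}, applied to all pairs of grid points, replaces this by
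$f_s(\bar u,\bar u')$. Finally, $f_s$ is Lipschitz by
Lemma~\ref{lem:basic}(b), so the rounding costs $O(\lambda)$.
\end{proof}

\section{Global approximation: proof of Proposition~\ref{prop:global}}
\label{sec:global}

\subsection{Forces at a given scale}

Fix $t\in\T$ with $t\ge2\tau$, and $r\in[1/m_{t-\tau},1/m_t]$. Let $p_r$ be the
heat kernel on $\Lambda$ with Fourier transform $e^{-r^2\epsilon(k)/2}$, and
put $h\coloneqq p_r/p_r(0)$. Standard heat kernel bounds give $0\le h\le1$ and,
for $j=1,2$,
\begin{equation}\label{eq:h}
 \sum_xh_x\asymp\|h\|^2\asymp r^4,\qquad|\nabla^jh|\le Cr^{-j},\qquad
 \sum_x|\nabla^jh_x|\le Cr^{4-j}.
\end{equation}
Since $m_tr\le1$ and $g_t(x,y)\le C(1+|x-y|)^{-2}$, we get $g_t|A_th|\le C$.
By Lemma~\ref{lem:basic}(b),
\begin{equation}\label{eq:L1}
 \E|\phi_x[vh]-\phi_x[v'h]|\le C|v-v'| .
\end{equation}
For $|v|\le1$, the function $u+vh$ is flat at every level $s\le t-2\tau$.
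Define
\begin{gather*}
 \mathcal F(u,v)\coloneqq\frac{h\cdot F[u+vh]}{\sqrt\lambda\,\|h\|},\qquad
 \cC(u,v)\coloneqq\E\bigl[\mathcal F(u,v)\mathcal F(0,0)\bigr],\\
 \Theta(u,v)\coloneqq\|h\|^{-2}\sum_xh_x\,
 \E\,\varrho\bigl(\phi_x[u+vh]-\phi_x[0]\bigr).
\end{gather*}
The process $\mathcal F$ is stationary, $a_0$-subgaussian and continuous in
$L^2$. So $\cC$ is continuous and positive definite on $\R^2$. Since
$h\cdot F[u+vh]=\partial_vG[u+vh]$, identity \eqref{eq:identity} gives
\begin{equation}\label{eq:ThetaC}
 \partial_v\Theta=\cC .
\end{equation}

\begin{lemma}\label{lem:mixture}
Up to $o(1)$, uniformly in $u$, $\Gamma_t(u)$ is an average of $\cC(u,0)$ over
$r$, with weights that do not depend on $u$.
\end{lemma}

\begin{proof}
Let $\ell=\ell_{t-\tau}$. Consider the multipliers
\[
 J_1(k)=\frac{|\hat q(k)|^2}{(m_t^2+\epsilon(k))^2},\qquad
 J_2(k)=\int_\ell^{1/m_t}2r^3e^{-r^2\epsilon(k)}\dd r .
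\]
For $m_t\le|k|\le1/\ell$, both equal
$\epsilon(k)^{-2}(1+O(m_t^2|k|^{-2}+\ell^2|k|^2))$. Outside this range, both
have integral $O(1)$, by \eqref{eq:qhat}. Hence $\int_k|J_1-J_2|\le C$, and
\[
 \lambda\int_kJ_2=\frac{\lambda}{8\pi^2}\log\frac1{m_t\ell}+O(\lambda)
 =\tau+O(\omega^2).
\]
The cross spectral density of $F[u]$ and $F[0]$ has modulus at most
$\lambda a_0$. Its integral against $J_1$ is $\tau\Gamma_t(u)$. Its integral
against $J_2$ is $\lambda\int_\ell^{1/m_t}2r^3\|p_r\|^2\,\cC(u,0)\,\dd r$, and
the total weight here is $\lambda\int_kJ_2$.
\end{proof}

\begin{lemma}\label{lem:coarse}
For $|v|\le1$, we have
$\Theta(u,v)=\|h\|^{-2}\sum_xh_x\,\rho_t(u+vh_x)+O(\sqrt\tau)$.
\end{lemma}

\begin{proof}
Tile $\Lambda$ by cubes of level $s=t-2\tau$. By Proposition~\ref{prop:local},
Corollary~\ref{cor:subg} and \eqref{eq:equi}, for each cube $Q$ and each
$x\in Q$,
\[
 \E\av{\varrho(\phi[u+vh]-\phi[0])}=\rho_s(u+v\av h)+O(\sqrt\tau)
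 =\rho_t(u+vh_x)+O(\sqrt\tau).
\]
By \eqref{eq:h}, replacing the weights $h_x$ by their cube averages costs
$O(\ell_s/r)$, which is negligible.
\end{proof}

For $\delta\le1$, let $k_\delta(v)\coloneqq\delta^{-1}(1-|v|/\delta)_+$ and
$\cC^\delta(u)\coloneqq\int k_\delta(v)\cC(u,v)\dd v$. Since
$0\le\hat k_\delta\le1$, Bochner's theorem shows that
\begin{equation}\label{eq:pd}
 \cC(\cdot,0)-\cC^\delta\quad\text{is positive definite.}
\end{equation}
Integrate by parts in $v$, and use \eqref{eq:ThetaC}, Lemma~\ref{lem:coarse}
and \eqref{eq:rho}. This gives
\begin{equation}\label{eq:Cdelta}
 \cC^\delta(u)=\int w_\delta(\kappa)\cos(\kappa u)\,\mu_t(\dd\kappa)
 +O(\sqrt\tau/\delta),\qquad
 w_\delta(\kappa)\coloneqq\|h\|^{-2}\sum_xh_x^2\,\hat k_\delta(\kappa h_x),
\end{equation}
where $(1-\kappa^2\delta^2)_+\le w_\delta\le1$. Take $\delta=\lambda^{1/10}$.
Then \eqref{eq:pd}, \eqref{eq:Cdelta} and Lemma~\ref{lem:mixture} yield the
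one-sided bound
\begin{equation}\label{eq:LB}
 \Gamma_t(0)-\Gamma_t(u)\ge Y_t(u)-o(1),\qquad
 Y_t(u)\coloneqq\int_{|\kappa|\le\lambda^{-1/20}}
 (1-\cos\kappa u)\,\mu_t(\dd\kappa).
\end{equation}

\subsection{Regularity of the correlator at the origin}

The bound \eqref{eq:LB} already forces $\rho_t$ to be nearly linear near the
origin, down to a polynomially small scale. For $t\in\T$, let
\[
 K\coloneqq\lambda^{-1/40},\qquad
 b_t\coloneqq\min_{s\in\T,\ s\le t}\mu_s([-K,K]).
\]

\begin{lemma}\label{lem:reg}
For every $\eta>0$ there is $\eps>0$ such that, for all small $\lambda$ and all
$t\in\T$,
\[
 |\rho_t(u)-b_tu|\le2\eta|u|+C\lambda^{1/40}\qquad(|u|\le\eps).
\]
\end{lemma}

\begin{proof}
Fix $t_*\in\T$ and put $b=b_{t_*}$. By oddness, we may take $u\ge0$.

\emph{Upper bound.} Let $s\le t_*$ attain the minimum that defines $b$. By
\eqref{eq:rho}, $\rho_s(v)\le bv+a_0/K$ for $v\ge0$. If $s<t_*$, apply
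\eqref{eq:recursion}. There $u+\xi_u$ is nonnegative by
Lemma~\ref{lem:basic}(b), and it has mean $u$. So
$\rho_{t_*}(u)\le bu+C/K$.

\emph{Lower bound: the barrier.} Choose $\eps_0\in(0,1)$ with
$\Delta_0\ge a_0-\eta$ on $[0,\eps_0]$, and put $C_1=2a_0/\eps_0$. For
$\alpha\in(0,\frac12]$, to be fixed below, define
\begin{align*}
 Z_t(u_1,u_2)&\coloneqq\rho_t(u_1)-\rho_t(u_2)+(b-\eta)(u_2-u_1),\\
 W(u_1,u_2)&\coloneqq C_1u_2^{\alpha-1}(u_2^2-u_1^2),\qquad
 S_t\coloneqq\sup_{0\le u_1\le u_2}(Z_t-W).
\end{align*}
On this domain, $Z_t\le2a_0(u_2-u_1)$. In particular, $Z_t\le W$ when
$u_2\ge\eps_0$. By \eqref{eq:equi} and the choice of $\eps_0$, we have
$S_t\le C\sqrt\tau$ for $t\le\tau$. We claim that
\begin{equation}\label{eq:S}
 S_t\le\max\{1/K,\ S_{t-\tau}+C\omega\}\qquad(t\in\T,\ 2\tau\le t\le t_*).
\end{equation}
Since $\omega/\tau=o(1/K)$, the claim gives $S_{t_*}\le2/K$. Taking $u_1=0$, we
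get $\rho_{t_*}(u)\ge(b-\eta)u-C_1u^{1+\alpha}-2/K$, which proves the lemma.

\emph{Ellipticity at a maximum.} Suppose that $S_t>1/K$. The supremum is
attained at some $(u_1,u_2)$ with $u_2-u_1\ge1/(2a_0K)$. Put
$\zeta=\lambda^{1/30}$. Since $W$ is nonincreasing in $u_1$, maximality gives
\[
 \rho_t(u_1+z)-\rho_t(u_1)\le(b-\eta)z\qquad(0\le z\le\zeta).
\]
On the other hand, \eqref{eq:rho} and the Cauchy--Schwarz inequality give
\[
 |\rho_t(z)-\rho_t(u_1+z)+\rho_t(u_1)|
 \le\int|1-e^{i\kappa u_1}|\,\frac{|1-e^{i\kappa z}|}{|\kappa|}\,\mu_t(\dd\kappa)
 \le z\sqrt{2a_0Y_t(u_1)}+4a_0\lambda^{1/20}.
\]
Moreover, $K\zeta\to0$ and $\mu_t([-K,K])\ge b$, so
\[
 \int_0^\zeta\rho_t(z)\dd z
 =\int\frac{1-\cos\kappa\zeta}{\kappa^2}\,\mu_t(\dd\kappa)
 \ge(b-o(1))\frac{\zeta^2}2 .
\]
Integrating the two previous bounds over $z\in[0,\zeta]$, we find
$\eta-o(1)\le\sqrt{2a_0Y_t(u_1)}$. Thus
$Y_t(u_1)\ge c_\eta\coloneqq\eta^2/(4a_0)$. Since
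$Y_t(u_1)\le a_0\lambda^{-1/10}u_1^2$, we also get
$u_1\ge c\eta\lambda^{1/20}$.

\emph{Proof of \eqref{eq:S}.} Let $\xi_1,\xi_2$ be independent, with the laws
of $\xi_{u_1},\xi_{u_2}$ in \eqref{eq:recursion} for $s=t-\tau$. Then
\[
 Z_t(u_1,u_2)=\E\,Z_{t-\tau}(u_1+\xi_1,u_2+\xi_2)+O(\omega).
\]
By \eqref{eq:LB}, $\E\xi_1^2\ge c_\eta\tau$. Also $\E\xi_2^2\le C_2\tau$ for
some constant $C_2$. Outside a negligible event, $|\xi_i|\le\lambda^{1/7}$, and
the displaced point then stays in the domain. There
$Z_{t-\tau}\le S_{t-\tau}+W$. We have
\[
 \partial_1^2W=-2C_1u_2^{\alpha-1},\qquad
 \partial_2^2W\le2\alpha C_1u_2^{\alpha-1},
\]
and the third derivatives of $W$ are $O(C_1u_2^{\alpha-2})$. Taylor's formula
gives
\[
 S_t\le S_{t-\tau}+C_1u_2^{\alpha-1}\tau
 \bigl(-c_\eta+\alpha C_2+C\sqrt\tau/u_2\bigr)+C\omega .
\]
Here $\sqrt\tau/u_2\to0$. With $\alpha=\min\{\frac12,c_\eta/(2C_2)\}$, the
bracket is negative, and \eqref{eq:S} follows.
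\end{proof}

Since $\eta$ is arbitrary, Lemmas~\ref{lem:coarse} and~\ref{lem:reg} give
\begin{equation}\label{eq:meso}
 \Theta(0,v)=b_tv+o(\delta)\qquad\text{for }0\le v\le\delta,\quad
 \lambda^{1/50}\le\delta\le\lambda^{1/100}.
\end{equation}

\subsection{From mesoscopic to infinitesimal shifts}

We need the slope of $\Theta$ at $v=0$. For very small $v$, the error in
Lemma~\ref{lem:coarse} is larger than $\Theta$ itself. The idea is that $\Theta$
is nonlinear only because of rare regions where the displacement becomes large.
We stop at the scale where this happens, and apply Lemma~\ref{lem:reg} there.

\begin{lemma}\label{lem:micro}
We have $\cC(0,0)=b_t+o(1)$.
\end{lemma}

\begin{proof}
Let $N=\lfloor\lambda^{-1/100}\rfloor$ and $\delta_0=\lambda^{0.52}$.

\emph{Step 1: shifts below $\sqrt\lambda$.} We have
$h\cdot F=A_th\cdot\psi$. So \eqref{eq:h} and \eqref{eq:L1} give
$\E|\mathcal F(0,v)-\mathcal F(0,0)|\le Cv/\sqrt\lambda$. For
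$0\le v\le\delta_0$ this tends to zero. So does the $L^2$ norm, because
$\mathcal F$ is subgaussian. By \eqref{eq:ThetaC},
\begin{equation}\label{eq:step1}
 \cC(0,0)=\Theta(0,\delta_0)/\delta_0+o(1).
\end{equation}

\emph{Step 2: multiplying the shift by $N$.} We claim that
\begin{equation}\label{eq:N}
 N\Theta(0,\delta)-\Theta(0,N\delta)=o(N\delta)\qquad
 \text{if }\delta\ge\delta_0\text{ and }N\delta\le\lambda^{1/100}.
\end{equation}
Let $X^i=\phi[i\delta h]-\phi[(i-1)\delta h]$ for $1\le i\le N$. These fields
all have the same law. Put
\[
 D_x\coloneqq\sum_i\varrho(X_x^i)-\varrho\Bigl(\sum_iX_x^i\Bigr).
\]
The left side of \eqref{eq:N} equals $\|h\|^{-2}\sum_xh_x\E D_x$. As in
Lemma~\ref{lem:coarse}, it suffices to prove that $\E\av D=o(N\delta)$ for
each cube $Q$ of level $n\tau=t-2\tau$.

Let $x$ be uniform in $Q$ and independent of $V$. For $0\le j\le n$, let $Q_j$
be the cube of level $j\tau$ that contains $x$, and put $Q_{-1}=\{x\}$. The
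$\sigma$-fields $\mathcal G_j=\sigma(V,Q_j)$ increase as $j$ decreases. Along
this filtration, $X_j^i\coloneqq\langle X^i\rangle_{Q_j}$ is a martingale and
$H_j\coloneqq\sum_i|X_j^i|$ is a submartingale. By
Proposition~\ref{prop:local}, for $j\ge0$,
\[
 \E[D_x\mid\mathcal G_j]=I_j+E_j,\qquad
 I_j\coloneqq\sum_i\rho_{j\tau}(X_j^i)-\rho_{j\tau}\Bigl(\sum_iX_j^i\Bigr),
 \qquad\|E_j\|_{L^2}\le CN\omega .
\]
Set $I_{-1}=D_x$ and $E_{-1}=0$.

Fix $\eta>0$, and take $\eps$ from Lemma~\ref{lem:reg}. Decrease it so that
$|\varrho(u)-a_0u|\le2\eta|u|$ for $|u|\le\eps$. Let $\sigma$ be the largest
$j\ge0$ with $H_j>\eps/2$, or $-1$ if there is none. This is a stopping time.
By \eqref{eq:L1},
\begin{equation}\label{eq:stop}
 \E H_\sigma\le\E H_{-1}\le CN\delta,\qquad
 \mathbb P(\sigma\ge0)\le CN\delta/\eps .
\end{equation}

By Corollary~\ref{cor:subg}, outside a negligible event,
$|X_n^i|\le\delta+\lambda^{1/7}$ and $|X_j^i-X_{j+1}^i|\le\lambda^{1/7}$ for all
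$i,j$. Then $H_n=o(1)$ and all increments of $H$ are $o(1)$, so
$H_\sigma\le\eps$. The linear parts in $I_\sigma$ cancel, and
Lemma~\ref{lem:reg} gives
\[
 |I_\sigma|\le4\eta H_\sigma+CN\lambda^{1/40}\mathbf 1_{\{\sigma\ge0\}}
 \le5\eta H_\sigma .
\]
For the last inequality, note that $N\lambda^{1/40}\to0$, while
$H_\sigma>\eps/2$ on $\{\sigma\ge0\}$. On the negligible event, we use
$|I_\sigma|\le CN$.

For the error term, the Cauchy--Schwarz inequality and \eqref{eq:stop} give
\[
 \E|E_\sigma|\le\mathbb P(\sigma\ge0)^{1/2}
 \Bigl(\sum_j\|E_j\|_{L^2}^2\Bigr)^{1/2}
 \le CN\delta\Bigl(\frac{N\omega^2}{\eps\,\delta\,\tau}\Bigr)^{1/2}
 =o(N\delta),
\]
because $1-0.01-0.52-\frac13>0$. By optional stopping,
$\E\av D=\E[I_\sigma+E_\sigma]$. Its modulus is at most $(C\eta+o(1))N\delta$,
with $C$ independent of $\eta$. This proves \eqref{eq:N}.

\emph{Step 3: iteration.} Let $\delta_1=N^k\delta_0$, where $k$ is the least
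integer with $\delta_1\ge\lambda^{1/50}$. Then $k\le51$ and
$\delta_1\le\lambda^{1/100}$. By \eqref{eq:step1}, \eqref{eq:N} and
\eqref{eq:meso}, we get $\cC(0,0)=\Theta(0,\delta_1)/\delta_1+o(1)=b_t+o(1)$.
\end{proof}

\subsection{Conclusion of the proof}

Let $t_\lambda\in\T$ tend to $t$. The function $\sin(\kappa u)/\kappa$ vanishes
as $|\kappa|\to\infty$.  Hence $\mu_{t_\lambda}$ converges vaguely to the unique
symmetric finite measure $\pi_t$ with
$\rho^*(t,u)=\int\kappa^{-1}\sin(\kappa u)\,\pi_t(\dd\kappa)$. It follows that
$\Delta(t,u)=\int\cos(\kappa u)\,\pi_t(\dd\kappa)$.

By Lemma~\ref{lem:reg}, $b_{t_\lambda}\to a(t)=\pi_t(\R)$, and
$|\rho^*(t,u)/u-a(t)|\le2\eta$ for $0<|u|\le\eps$. So $a$ is a uniform limit of
continuous functions. Thus $\pi_t$ is vaguely continuous in $t$, with
continuous mass. It is therefore weakly continuous, and $\Delta$ is jointly
continuous.

Now let $t_\lambda\ge2\tau$ and $\delta=\lambda^{1/50}$, and consider $\cC$ at
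time $t_\lambda$, with any admissible choice of $r$. By \eqref{eq:ThetaC} and
\eqref{eq:meso},
\[
 \cC^\delta(0)=\frac2{\delta^2}\int_0^\delta\Theta(0,v)\,\dd v
 =b_{t_\lambda}+o(1).
\]
By Lemma~\ref{lem:micro}, the positive definite function in \eqref{eq:pd} is
$o(1)$ at the origin. Hence it is $o(1)$ everywhere. The measures
$w_\delta\mu_{t_\lambda}$ in \eqref{eq:Cdelta} converge vaguely to $\pi_t$, and
their masses converge to $a(t)$. So they converge weakly, and
$\cC(u_\lambda,0)\to\Delta(t,u)$, uniformly in $r$. Lemma~\ref{lem:mixture}
completes the proof of Proposition~\ref{prop:global}.\qed

\section{Uniqueness and formation of the cusp}\label{sec:pde}

Let $\Delta$ be a solution of \eqref{eq:FRG}. The function
$B(t,\cdot)-B(0,\cdot)+\frac12\int_0^ty^2\dd s$ is even, vanishes at $0$, and
has zero second distributional derivative. So it vanishes, and we have the
classical identity
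\begin{equation}\label{eq:B}
 \partial_tB=-\tfrac12y^2 .
\end{equation}
Write $\Delta(t,u)=\int\cos(\kappa u)\,\pi_t(\dd\kappa)$, with $\pi_t$
symmetric. In Fourier variables, \eqref{eq:FRG} reads
$\partial_t\pi=\kappa^2(\frac12\pi*\pi-a\pi)$. Equivalently,
$\pi=\mathcal T_a\pi$, where
\begin{equation}\label{eq:Duhamel}
 (\mathcal T_a\nu)_t\coloneqq e^{-\kappa^2\int_0^ta}\,\pi_0
 +\int_0^t\frac{\kappa^2}2\,e^{-\kappa^2\int_s^ta}\,(\nu_s*\nu_s)\,\dd s .
\end{equation}

\subsection{Uniqueness: proof of Proposition~\ref{prop:unique}}

We compare the geometric mean of two solutions in Fourier space with their
arithmetic mean in real space. Label the solutions by $i=1,2$, and put
$\bar a=\frac12(a_1+a_2)$.

The geometric mean of two measures is defined through their densities with
respect to a common reference measure. It commutes with products of measures.
By the Cauchy--Schwarz inequality, it is superadditive, and it can only
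increase under push-forward. Hence, by induction, the increasing sequence
$\mathcal T_{\bar a}^n0$ is bounded by $\sqrt{\pi^1\pi^2}$. Its limit $\nu$
satisfies
\begin{equation}\label{eq:nu}
 \nu=\mathcal T_{\bar a}\nu,\qquad
 \nu_t\le\sqrt{\pi_t^1\pi_t^2}\le\tfrac12(\pi_t^1+\pi_t^2).
\end{equation}
The family $\nu_t$ is vaguely continuous and tight. So
$\bar y(t,u)\coloneqq\bar a(t)-\int\cos(\kappa u)\,\nu_t(\dd\kappa)$ is
continuous and nonnegative, and
$\partial_t(\bar a-\bar y)=-\frac12\partial_u^2(\bar y^2)$. Define
\[
 U(t,u)\coloneqq\int_0^t
 \bigl[\tfrac12\bar y^2-\tfrac14(y_1^2+y_2^2)\bigr](s,u)\,\dd s,\qquad
 \tilde y\coloneqq\tfrac12(y_1+y_2).
\]
The three equations give $\partial_u^2U=\bar y-\tilde y$. By convexity of the
square,
\[
 \partial_tU\le\tfrac12(\bar y^2-\tilde y^2)
 =\tfrac12(\bar y+\tilde y)\,\partial_u^2U .
\]
The function $U$ is bounded and vanishes at $t=0$. The coefficient is bounded
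and nonnegative. By the classical maximum principle, $U\le0$.

At $u=0$ we have $y_1=y_2=0$, so $U\le0$ forces $\bar y(t,0)=0$. This means
that $\nu_t(\R)=\bar a(t)$. Both inequalities in \eqref{eq:nu} are then
equalities, and $\pi_t^1=\pi_t^2$.\qed

\subsection{The Larkin transition: proof of Theorem~\ref{thm:Larkin}}

\emph{Item (1).} Integrate \eqref{eq:B} over $[s,t]$, divide by $u^2/2$, and
let $u\to0$.

\emph{Item (2), before the Larkin time.} Suppose that $z_0<\infty$. Let
$P\coloneqq\frac12a_0u^2-B$. By item (1),
$\partial_u^2P=a_0-\Delta\ge y\ge0$. Hence
$\partial_tP\le\frac12(\partial_u^2P)^2$. Also $P(0,u)\le z_0u^4/24$. For
$t<t_{\rm L}$, the function
\[
 P^*(t,u)\coloneqq\frac{z_0u^4}{24(1-3z_0t)}
\]
solves $\partial_tP^*=\frac12(\partial_u^2P^*)^2$. So
$\partial_t(P-P^*)\le c(t,u)\,\partial_u^2(P-P^*)$ with $c\ge0$. Moreover,
$P-P^*\to-\infty$ as $|u|\to\infty$. The maximum principle gives $P\le P^*$.
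Dividing by $u^2$ and letting $u\to0$, we get $a(t)=a_0$. By continuity, this
extends to $t=t_{\rm L}$.

\emph{Item (2), after the Larkin time.} Suppose that $a(t_1)=a_0$. Then $a=a_0$
on $[0,t_1]$, and there $\partial_u^2P=y$ and $\partial_tP=\frac12y^2$. For
small $\eps>0$, let $\mathsf L\coloneqq\log(1+1/\eps)$ and
\[
 I(t)\coloneqq\int_0^\infty\frac{y(t,u)}{(u+\eps)^3}\,\dd u
 =12\int_0^\infty\frac{P(t,u)}{(u+\eps)^5}\,\dd u .
\]
This function is bounded on $[0,t_1]$. The range $u>1$ contributes at most
$a_0$ to the first integral. By the Cauchy--Schwarz inequality on $[0,1]$,
\[
 I'(t)=6\int_0^\infty\frac{y^2}{(u+\eps)^5}\,\dd u
 \ge\frac6{\mathsf L}\,(I(t)-a_0)_+^2 .
\]
Since $y(0,u)/u^2\to z_0/2$ as $u\to0$, we have $I(0)/\mathsf L\to z_0/2$ as
$\eps\to0$. Boundedness of $I$ requires $t_1\le\mathsf L/(6(I(0)-a_0))$.
Letting $\eps\to0$ gives $t_1\le t_{\rm L}$.

\emph{Item (3).} Since $B\ge0$, \eqref{eq:B} gives
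$\int_0^ty(s,u)^2\dd s\le2(R(0)-R(u))$. Average over $u\in[0,n]$ and let
$n\to\infty$. The limit of the right side is at most $2R(0)$. By
\eqref{eq:Duhamel}, $\pi_s(\{0\})=0$, so the average of $y(s,\cdot)$ tends to
$a(s)$. Jensen's inequality and Fatou's lemma give $\int_0^ta^2\le2R(0)$. The
Cauchy--Schwarz inequality concludes the proof.\qed

\begin{thebibliography}{DEHP24}

\bibitem[BBM96]{BBM96} L. Balents, J.-P. Bouchaud, M. M\'ezard,
\emph{The large scale energy landscape of randomly pinned objects},
J. Phys. I France 6 (1996).

\bibitem[BS91]{BS91} G. Barles, P. E. Souganidis,
\emph{Convergence of approximation schemes for fully nonlinear second order
equations}, Asymptotic Anal. 4 (1991).

\bibitem[BK24]{BK24} G. Ben Arous, P. Kivimae,
\emph{The free energy of the elastic manifold}, preprint (2024).

\bibitem[BCC+26]{BCC26} Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu,
Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie, N. Zygouras,
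\emph{The Critical 2D KPZ Process}, arXiv:2610.31614.

\bibitem[BL00]{BL00} S. G. Bobkov, M. Ledoux,
\emph{From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev
inequalities}, Geom. Funct. Anal. 10 (2000).

\bibitem[CSZ17]{CSZ17} F. Caravenna, R. Sun, N. Zygouras,
\emph{Universality in marginally relevant disordered systems},
Ann. Appl. Probab. 27 (2017).

\bibitem[Che26]{Che26} W.-K. Chen,
\emph{A Gaussian convexity for logarithmic moment generating functions with
applications in spin glasses} (2026).

\bibitem[CIL92]{CIL92} M. G. Crandall, H. Ishii, P.-L. Lions,
\emph{User's guide to viscosity solutions of second order partial differential
equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[DEHP24]{DEHP24} B. Dembin, D. Elboim, D. Hadas, R. Peled,
\emph{Minimal surfaces in random environment}, arXiv:2401.06768.

\bibitem[DEP25]{DEP25} B. Dembin, D. Elboim, R. Peled,
\emph{Minimal surfaces in strongly correlated random environments},
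arXiv:2504.10379.

\bibitem[DG22]{DG22} A. Dunlap, Y. Gu,
\emph{A forward-backward SDE from the 2D nonlinear stochastic heat equation},
Ann. Probab. 50 (2022).

\bibitem[Fis86]{Fis86} D. S. Fisher,
\emph{Interface fluctuations in disordered systems: $5-\epsilon$ expansion and
failure of dimensional reduction}, Phys. Rev. Lett. 56 (1986).

\bibitem[GL95]{GL95} T. Giamarchi, P. Le Doussal,
\emph{Elastic theory of flux lattices in the presence of weak disorder},
Phys. Rev. B 52 (1995).

\bibitem[GT26]{GT26} Y. Gu, L.-C. Tsai,
\emph{Log log fluctuations of the Stochastic Heat Flow}, preprint (2026).

\bibitem[Ish95]{Ish95} H. Ishii,
\emph{On the equivalence of two notions of weak solutions, viscosity solutions
and distribution solutions}, Funkcial. Ekvac. 38 (1995).

\bibitem[Lar70]{Lar70} A. I. Larkin,
\emph{Effect of inhomogeneities on the structure of the mixed state of
superconductors}, Sov. Phys. JETP 31 (1970).

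\bibitem[LD06]{LD06} P. Le Doussal,
\emph{Finite-temperature functional RG, droplets and decaying Burgers
turbulence}, Europhys. Lett. 76 (2006).

\bibitem[LX26]{LX26} Z. Liu, Z. Xie,
\emph{Moments comparison inequalities for Critical 2d Stochastic Heat Flow,
polymers and GMC}, arXiv:2609.12820.

\bibitem[Mau91]{Mau91} B. Maurey, \emph{Some deviation inequalities},
Geom. Funct. Anal. 1 (1991).

\bibitem[Mid92]{Mid92} A. A. Middleton,
\emph{Asymptotic uniqueness of the sliding state for charge-density waves},
Phys. Rev. Lett. 68 (1992).

\bibitem[Pr\'e73]{Pre73} A. Pr\'ekopa,
\emph{On logarithmic concave measures and functions},
Acta Sci. Math. (Szeged) 34 (1973).

\bibitem[Pri58]{Pri58} R. Price,
\emph{A useful theorem for nonlinear devices having Gaussian inputs},
IRE Trans. Inform. Theory 4 (1958).

\bibitem[Wie22]{Wie22} K. J. Wiese,
\emph{Theory and experiments for disordered elastic manifolds, depinning,
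avalanches, and sandpiles}, Rep. Prog. Phys. 85 (2022).

\end{thebibliography}

\end{document}
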